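\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\ee}{\textup{e}}
\newcommand{\dens}{\overline{\delta}}

\begin{document}

\title[Finitely many linear obstructions]{Finitely many linear obstructions to Euclidean density theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
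Euclidean density theorems are usually proved for one shape at a time, and they fail for every shape that is not inscribed in a sphere. We fix the set instead and let the configuration vary. Let $A\subseteq\R^d$, $d\geq2$, have positive upper Banach density. We prove that the configurations of any given number of points having no isometric copy in $A$ all lie within bounded distance of finitely many proper linear subspaces. The remaining configurations occur essentially at least as often as in a random set of the same density. The number of points is not restricted in terms of $d$. Consequently, $A$ contains all large dilates of almost every finite configuration, and it contains every sufficiently lacunary configuration. We also obtain a density theorem for all anisotropic families with linearly independent trajectories. For distinct exponents, it brings Kova\v{c}'s theorem on anisotropic simplices from $\R^{n+1}$ down to the plane and allows the simplices to degenerate.
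\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of previous results}
A \emph{density theorem} guarantees that a measurable set $A\subseteq\R^d$ occupying a positive proportion of the space contains isometric copies of prescribed large configurations. The proportion is measured by the \emph{upper Banach density},
\[ \dens(A):=\limsup_{R\to\infty}\sup_{x\in\R^d}\frac{|A\cap(x+[0,R]^d)|}{R^d}. \]
Furstenberg, Katznelson, and Weiss \cite{FKW} and Falconer and Marstrand \cite{FM} proved that a planar set with $\dens(A)>0$ determines all large distances. Bourgain \cite{B} passed from pairs of points to simplices:
\begin{itemize}
\item[] \emph{If $\Delta$ is the vertex set of a non-degenerate $n$-simplex, then each $A\subseteq\R^{n+1}$ with $\dens(A)>0$ contains an isometric copy of $\lambda\Delta$ for all large $\lambda$.}
\end{itemize}
Lyall and Magyar later handled products of simplices \cite{LM2} and a wide class of distance graphs \cite{LM1}.

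Kova\v{c} \cite{K} began the study of families whose edges grow at different rates. His first theorem is the following:
\begin{itemize}
\item[] \emph{If $v_1,\ldots,v_n$ are linearly independent and $a_1,\ldots,a_n>0$, then each $A\subseteq\R^{n+1}$ with $\dens(A)>0$ contains an isometric copy of $\{0,\lambda^{a_1}v_1,\ldots,\lambda^{a_n}v_n\}$ for all large $\lambda$.}
\end{itemize}
He also treated anisotropic boxes and trees, and noted that his method has difficulties already with triangles of sides $\lambda,\lambda^2,\lambda^2$.

For rigid configurations, all of these theorems need the dimension to grow with the number of points, and they only concern sets lying on a sphere. The latter restriction is explained by an example of Bourgain \cite{B}, generalized by Graham \cite{G}:
\begin{itemize}
\item[] \emph{If a finite set $P\subset\R^d$ does not lie on a sphere, then some $A\subseteq\R^d$ with $\dens(A)>0$ contains no isometric copy of $\lambda P$ for an unbounded set of $\lambda$.}
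\end{itemize}
This applies to almost every configuration of at least $d+2$ points. Results on general configurations have therefore either weakened the conclusion or strengthened the hypothesis. Ziegler \cite{Z}, extending a result on triangles from \cite{FKW}, found all large dilates of any configuration in every fixed \emph{neighborhood} of $A$. The papers \cite{FKY,KS} study how close to $1$ the density must be in order to force exact copies.

\subsection{Statements of new results}
Graham's set is designed for a given configuration. We ask how many configurations a single set can avoid.

Fix integers $d\geq2$ and $n\geq1$. A \emph{configuration} is a tuple $p=(p_0,\ldots,p_n)\in(\R^d)^{n+1}$. Put $\K:=\R$ if $d\geq3$. If $d=2$, put $\K:=\C$ and identify $\R^2$ with $\C$. A \emph{relation} is a nonzero vector $c\in\K^{n+1}$ with $c_0+\cdots+c_n=0$, and we write
\[ p(c):=c_0p_0+c_1p_1+\cdots+c_np_n\in\R^d. \]
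The number $|p(c)|$ is unchanged by translations and rotations of $p$. The frequency with which $p$ occurs in $A$ is
\[ \dens_p(A):=\limsup_{R\to\infty}\sup_{x\in\R^d}\frac1{R^d}\int_{x+[0,R]^d}\int_{\textup{SO}(d)}\prod_{j=0}^n\mathbf{1}_A(y+Up_j)\dd U\dd y, \]
where $\textup{d}U$ is the Haar probability measure. Here is our main result.

\begin{theorem}\label{thm:main}
For every measurable $A\subseteq\R^d$ with $\dens(A)>0$ and every $\varepsilon>0$ there exist finitely many relations $c^1,\ldots,c^N$ such that
\[ \dens_p(A)\geq\dens(A)^{n+1}-\varepsilon \]
for every configuration $p$ satisfying
\begin{equation}\label{eq:far}
|p(c^t)|\geq1\quad\text{for }t=1,\ldots,N.
\end{equation}
In particular, taking $\varepsilon<\dens(A)^{n+1}$, the set $A$ contains an isometric copy of every configuration satisfying \eqref{eq:far}.
\end{theorem}

The relations are not normalized, so \eqref{eq:far} says that $p$ stays outside fixed neighborhoods of $N$ linear subspaces. Among the configurations inside a ball of radius $\lambda$, only a proportion $O(\lambda^{-d})$ violates it. The first consequence is a general anisotropic density theorem.

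\begin{theorem}\label{thm:aniso}
Let each of $q_1,\ldots,q_n\colon(0,\infty)\to\R^d$ be a finite sum of functions $\lambda\mapsto\lambda^av$ with $a>0$ and $v\in\R^d$. Suppose that $q_1,\ldots,q_n$ are linearly independent over $\K$ as functions. Then every measurable $A\subseteq\R^d$ with $\dens(A)>0$ contains an isometric copy of $\{0,q_1(\lambda),\ldots,q_n(\lambda)\}$ for all sufficiently large $\lambda$.
\end{theorem}

For $q_k(\lambda)=\lambda^{a_k}v_k$ the hypothesis only asks that vectors \emph{sharing an exponent} be independent over $\K$. Thus Kova\v{c}'s theorem holds in $\R^n$ for all exponents when $n\geq3$. For distinct exponents, the plane already accommodates any number of arbitrary nonzero vectors $v_k$. For instance, a planar set of positive density contains copies of the collinear sets
\[ \{0,\lambda,\lambda^2,\ldots,\lambda^n\}\quad\text{and}\quad\{0,\lambda,2\lambda+\lambda^{1/2}\} \]
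for all large $\lambda$, although it need not contain copies of $\{0,\lambda,2\lambda\}$.

Theorem~\ref{thm:main} also gives statements that are uniform in the shape.

\begin{corollary}\label{cor:uniform}
Let $A\subseteq\R^d$ be measurable with $\dens(A)>0$. There is a number $\lambda_0=\lambda_0(A,n)$ for which \textup{(a)} and \textup{(b)} below hold. Moreover, \textup{(c)} holds.
\begin{itemize}
\item[(a)] $A$ contains an isometric copy of every set $\{0,p_1,\ldots,p_n\}\subset\R^d$ with $|p_1|\geq\lambda_0$ and $|p_{k+1}|\geq\lambda_0|p_k|$ for $1\leq k<n$.
\item[(b)] If $d\geq3$ and $n\leq d$, then $A$ contains the vertices of an isometric copy of every $n$-simplex whose altitudes are all at least $\lambda_0$.
\item[(c)] For every $p$ outside a finite union of proper linear subspaces of $(\R^d)^{n+1}$, the set $A$ contains isometric copies of $\lambda p$ for all sufficiently large $\lambda$. If $d=n=2$, then this holds for $p=(0,1,z)$ with all but finitely many $z\in\C$.
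\end{itemize}
\end{corollary}

Part (a) covers the triangles with sides $\lambda,\lambda^2,\lambda^2$, in the plane. Part (c) shows that the obstruction of Bourgain and Graham can affect only a few shapes at a time.

Conversely, every relation is an obstruction for some set. This leads to a characterization. Call a sequence of configurations $(p^{(i)})_{i=1}^\infty$ \emph{non-resonant} if $|p^{(i)}(c)|\to\infty$ for every relation $c$.

\begin{theorem}\label{thm:converse}
A sequence $(p^{(i)})$ is non-resonant if and only if it has the following property. For every measurable $A\subseteq\R^d$ with $\dens(A)>0$, every $C>0$, and all sufficiently large $i$, the set $A$ contains an isometric copy of each configuration $q$ with $\max_j|q_j-p^{(i)}_j|\leq C$.
\end{theorem}

\subsection{General scheme of the approach}
We prove that, along a non-resonant sequence, the values of bounded functions at the points $x+Up_0,\ldots,x+Up_n$ become independent, apart from correlations coming from very large scales. This is Theorem~\ref{thm:indep}. It resembles the joint ergodicity of independent polynomials, discovered by Frantzikinakis and Kra \cite{FK}. The main difficulty is specific to exact copies in Euclidean space: $A$ may oscillate at arbitrarily high frequencies and at arbitrarily many scales, and this cannot be removed by thickening.

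As in \cite{B,CMP,K}, we split a counting form into three parts. Here the splitting is dictated by the distribution of $\textup{L}^2$ energy over dyadic frequency scales. The \emph{structured part} comes from the lowest frequencies and produces the main term.

The \emph{error part} comes from the boundedly many scales that carry significant energy. At one such scale a tiny rotation acts like a translation of each point. Linearizations of this kind are familiar from smoothing inequalities such as \cite{CDR}. One Cauchy--Schwarz inequality then removes a point from the configuration, so we can argue by induction on $n$, much as in Furstenberg's treatment of weakly mixing systems \cite{F}. This reduces the matter to functions with a single local frequency, and for those the rotation creates oscillation unless a relation holds.

The \emph{uniform part} comes from all other scales. They are summed with no logarithmic loss by combining a jump inequality with a martingale argument in the angle of rotation.

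\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the notation and standard estimates. Theorem~\ref{thm:indep} is stated and proved in Section~\ref{sec:indep}. All results from the introduction are deduced in Section~\ref{sec:relations}. Section~\ref{sec:closing} describes what the method leaves undecided.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Basic notation}
Constants implied by $\lesssim$ and $O(\cdot)$ may depend on $d$, $n$, and the function $\varphi$ fixed below. Other dependencies are shown as subscripts. We write $\ee(t):=e^{2\pi\mathrm{i}t}$ and $G:=\textup{SO}(d)$, while $\fint$ denotes an average and $\textup{B}(\xi,\rho)$ an open ball. The normalized measure $\sigma_\ell$ on the sphere of radius $\ell$ about the origin satisfies
\begin{equation}\label{eq:decay}
|\widehat{\sigma_\ell}(\zeta)|\lesssim(\ell|\zeta|)^{-1/2};
\end{equation}
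see \cite[Chapter~VIII]{St}.

For $L\in\{1,2,4,\ldots\}$ we equip the torus $\T_L:=(\R/L\Z)^d$ with its Haar \emph{probability} measure, and identify functions on it with periodic functions on $\R^d$. The \emph{spectrum} of such a function is the set of $\zeta\in L^{-1}\Z^d$ at which its Fourier coefficient is nonzero. If $g$ has spectrum in $\textup{B}(\zeta_0,\rho)$, then Bernstein's inequality gives
\begin{equation}\label{eq:bernstein}
|g(x+y)-\ee(\zeta_0\cdot y)g(x)|\lesssim\rho|y|\,\|g\|_\infty.
\end{equation}

Given a continuous weight $\chi\colon G\to\C$ with $|\chi|\leq1$, define the \emph{counting form}
\[ \cN_p(f_0,\ldots,f_n):=\int_G\int_{\T_L}\chi(U)\prod_{j=0}^nf_j(x+Up_j)\dd x\dd U. \]
Only $\chi=1$ appears in the applications, but general weights are needed in the induction. The form does not change when $p$ is translated, and for every $j$ we have
\begin{equation}\label{eq:trivial}
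|\cN_p(f_0,\ldots,f_n)|\leq\|f_j\|_2\prod_{l\neq j}\|f_l\|_\infty.
\end{equation}

\subsection{Littlewood--Paley estimates}
Let $\cK$ be the class of Schwartz functions on $\R^d$ with compactly supported Fourier transform. Let $\cK^\circ$ consist of those whose Fourier transform also vanishes near the origin. For $\kappa\in\cK$ and $M\in\Z$ put $\kappa_M(x):=2^{Md}\kappa(2^Mx)$. Fix $\varphi\in\cK$ such that $0\leq\widehat\varphi\leq1$, $\widehat\varphi(\zeta)=1$ for $|\zeta|\leq1$, and $\widehat\varphi(\zeta)=0$ for $|\zeta|\geq2$. Set $\psi:=\varphi-\varphi_{-1}$ and
\[ S_Mf:=\varphi_M\ast f,\qquad\Delta_Mf:=\psi_M\ast f=S_Mf-S_{M-1}f. \]
Thus $\Delta_Mf$ has spectrum in $\{2^{M-1}\leq|\zeta|\leq2^{M+1}\}$. Also fix the least integer $s_*$ with $2^{s_*}>4n$.

Let $f$ be a function on $\T_L$ with $|f|\leq1$. Plancherel's theorem and the Littlewood--Paley inequality \cite[Chapters~4 and~6]{Gr} give, uniformly in $L$,
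\begin{equation}\label{eq:LP}
\sum_M\|\kappa_M\ast f\|_2^2\lesssim_\kappa1\quad(\kappa\in\cK^\circ),\qquad\Big\|\Big(\sum_M|\Delta_Mf|^2\Big)^{1/2}\Big\|_4\lesssim1.
\end{equation}

For $\tau>0$ let $J_\tau f(x)$ be the supremum of all $J$ for which there are integers $-s_*\leq M_1<M_1'\leq M_2<M_2'\leq\cdots\leq M_J<M_J'$ with $|S_{M_t'}f(x)-S_{M_t}f(x)|>\tau$ for each $t$. We need the \emph{jump inequality}
\begin{equation}\label{eq:jump}
\int_{\T_L}J_\tau f\lesssim\tau^{-2}.
\end{equation}
If $\varphi$ is replaced by a smooth compactly supported $\widetilde\varphi$ of integral $1$, then the bound $\int_{\R^d}J_\tau f\lesssim\tau^{-2}\|f\|_{\textup{L}^2(\R^d)}^2$ is a special case of \cite[Theorem~1.1]{JSW}. Applying it to the restriction of a periodic $f$ to an $O(1)$-neighborhood of a period cube gives \eqref{eq:jump} for $\widetilde\varphi$. One returns to $\varphi$ using $\sum_M\|(\varphi-\widetilde\varphi)_M\ast f\|_2^2\lesssim1$, which follows from Plancherel's theorem.

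\subsection{Conditional expectations on large tori}
Fix a non-principal ultrafilter $\omega$ on the positive integers. A statement holds \emph{for most $\nu$} if it holds on a set from $\omega$. Consider a sequence of tori $\T_{L_\nu}$ with $\lim_\omega L_\nu=\infty$. Let $\cA$ be the algebra of sequences $f=(f^\nu)$ of Borel functions $f^\nu\colon\T_{L_\nu}\to\C$ such that $\|f\|_\infty:=\sup_{\nu,x}|f^\nu(x)|$ is finite. Operators act on such sequences term by term. We define
\[ \M f:=\lim_\omega\int f^\nu,\quad\|f\|:=\lim_\omega\|f^\nu\|_2,\quad\cN_p(f_0,\ldots,f_n):=\lim_\omega\cN_p(f_0^\nu,\ldots,f_n^\nu). \]
The seminorm $\|F\|$ is also used for sequences of $\ell^2$-valued functions $F^\nu$ with bounded $\textup{L}^2$ norms.

For $R\in\{1,2,4,\ldots\}$ let $\E_R$ be the operator of averaging over the cubes of the grid $R\Z^d$. Let $\E$ be the operator of averaging over the whole torus. For $R\leq R'$ we have
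\begin{equation}\label{eq:pyth}
\|\E_RF-\E_{R'}F\|^2=\|\E_RF\|^2-\|\E_{R'}F\|^2.
\end{equation}
So $\|\E_RF\|$ is non-increasing in $R$, and $(\E_RF)_R$ is a Cauchy sequence. In particular, the limit
\[ \Pi(f_0,\ldots,f_n):=\lim_{R\to\infty}\M\Big(\prod_{j=0}^n\E_Rf_j\Big) \]
exists for all $f_j\in\cA$.

We call $F$ \emph{equidistributed} if $\|\E_RF-\E F\|\to0$ as $R\to\infty$. If $f_j$ is equidistributed for some $j$, then
\begin{equation}\label{eq:Pibound}
|\Pi(f_0,\ldots,f_n)|\leq|\M f_j|\prod_{l\neq j}\|f_l\|_\infty.
\end{equation}
If all of them are, then $\Pi(f_0,\ldots,f_n)=\prod_j\M f_j$.

\begin{lemma}\label{lm:equi}
If $F$ is equidistributed, then
\[ \lim_{m\to\infty}\|S_{-m}F-\E F\|=0\quad\text{and}\quad\lim_{\ell\to\infty}\|F\ast\sigma_\ell-\E F\|=0. \]
\end{lemma}

\begin{proof}
By Poincar\'e's inequality on cubes of side $R$, the operator $(1-\E_R)S_{-m}$ has norm $O(R2^{-m})$ on $\textup{L}^2$. So does its adjoint $S_{-m}(1-\E_R)$. Therefore
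\[ \|S_{-m}F-\E F\|\leq\|\E_RF-\E F\|+O(R2^{-m}\|F\|), \]
which gives the first claim. The spectrum of $F-S_{-m}F$ misses $\textup{B}(0,2^{-m})$, so \eqref{eq:decay} yields
\[ \|F\ast\sigma_\ell-\E F\|\leq\|S_{-m}F-\E F\|+O\big((2^m/\ell)^{1/2}\|F\|\big), \]
which gives the second one.
\end{proof}

\section{Asymptotic independence}\label{sec:indep}

\begin{theorem}\label{thm:indep}
For every sequence of tori as above, every weight $\chi$, all $f_0,\ldots,f_n\in\cA$, and every non-resonant sequence $(p^{(i)})$,
\begin{equation}\label{eq:indep}
\lim_{i\to\infty}\cN_{p^{(i)}}(f_0,\ldots,f_n)=\Pi(f_0,\ldots,f_n)\int_G\chi.
\end{equation}
\end{theorem}

We use induction on $n$, starting from $n=0$, where both sides equal $\M f_0\int_G\chi$. From now on, let $n\geq1$ and assume the theorem for configurations of $n$ points. We may suppose $\|f_j\|_\infty\leq1$. We usually omit the index $i$ and write $\lim_p$ for limits along the given sequence. Non-resonance is preserved when we pass to a subsequence, translate the configurations, or delete one of their points. It also implies $|p_j-p_k|\to\infty$ for $j\neq k$.

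Fix a countable set $\mathcal{D}\subset\cK^\circ$ that contains $\psi$ and is dense in $\cK^\circ$ in the $\textup{L}^1$ norm. For $\kappa,\kappa'\in\mathcal{D}$ consider the $\ell^2$-valued functions
\[ F_j^{\kappa,\kappa'}:=\Big((\kappa_M\ast f_j)\,\overline{(\kappa'_M\ast f_j)}\Big)_{M\geq0}. \]
Their $\textup{L}^2$ norms are $O_{\kappa,\kappa'}(1)$ by \eqref{eq:LP}. Call the tuple $(f_0,\ldots,f_n)$ \emph{homogeneous} if all $f_j$ and all $F_j^{\kappa,\kappa'}$ are equidistributed. We show in Subsection~\ref{subsec:reduction} that it suffices to treat homogeneous tuples, so assume homogeneity for now.

Write $\mathbf{f}=(f_0,\ldots,f_n)$. For a fixed $\nu$ we have
\[ \cN_p(\mathbf{f}^\nu)-\cN_p(S_0\mathbf{f}^\nu)=\sum_{M\geq1}\big(\cN_p(S_M\mathbf{f}^\nu)-\cN_p(S_{M-1}\mathbf{f}^\nu)\big). \]
The $M$-th difference telescopes into $n+1$ terms. Each has one entry $\Delta_Mf_j^\nu$, and its other entries are $S_Mf_l^\nu$ or $S_{M-1}f_l^\nu$. Lower the other entries to $S_{M-s_*}f_l^\nu$, one step at a time. The term reached at the end vanishes, because $n2^{M-s_*+1}<2^{M-1}$ prevents the frequencies from adding up to $0$. Hence the $M$-th difference is a sum of $O(1)$ \emph{model terms}
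\begin{equation}\label{eq:model}
\cL^\nu_{p,M}:=\cN_p(h_0,\ldots,h_n),\qquad
h_l=\begin{cases}\Delta_Mf_j^\nu&\text{if }l=j,\\ \Delta_{M-s_k}f_k^\nu&\text{if }l=k,\\ S_{M-s_l}f_l^\nu&\text{otherwise.}\end{cases}
\end{equation}
The parameters $j\neq k$ and $0\leq s_l\leq s_*$ run over a list that does not depend on $M$, $\nu$, or $p$. For a given model and $\eta>0$ let
\[ \cS_\nu:=\{M\geq1:\|\Delta_Mf_j^\nu\|_2^2>\eta\}. \]
This set has $O(1/\eta)$ elements by \eqref{eq:LP}.

We will establish the following three claims:
\begin{align}
&\lim_{m\to\infty}\sup_p\Big|\cN_p(S_{-m}\mathbf{f})-\Big(\prod_j\M f_j\Big)\int_G\chi\Big|=0,\label{eq:structured}\\
&\lim_p\cN_p(\kappa^0_M\ast f_0,\ldots,\kappa^n_M\ast f_n)=0,\label{eq:error}\\
&\lim_{\eta\to0}\,\limsup_p\,\lim_\omega\Big|\sum_{M\geq1,\,M\notin\cS_\nu}\cL^\nu_{p,M}\Big|=0.\label{eq:uniform}
\end{align}
In \eqref{eq:error}, $M=(M_\nu)$ is an arbitrary \emph{sequence} of nonnegative integers, and $\kappa^0,\ldots,\kappa^n\in\cK$ are arbitrary kernels, at least one of which belongs to $\cK^\circ$.

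These claims imply \eqref{eq:indep}. Indeed, the cardinality of $\cS_\nu$ is the same for most $\nu$, so its elements can be arranged into finitely many sequences $(M_\nu)$. By \eqref{eq:error} their contributions tend to $0$. Together with \eqref{eq:uniform}, this shows that $\cN_p(\mathbf{f})-\cN_p(S_0\mathbf{f})\to0$. For a fixed $m$, the difference $\cN_p(S_0\mathbf{f})-\cN_p(S_{-m}\mathbf{f})$ telescopes into $n+1$ terms covered by \eqref{eq:error} with $M=0$. It remains to apply \eqref{eq:structured}.

\subsection{Reduction to homogeneous tuples}\label{subsec:reduction}
The following argument is a substitute for the ergodic decomposition. Suppose that \eqref{eq:indep} is known for homogeneous tuples on all sequences of tori, and let $\mathbf{f}$ be arbitrary. Enumerate the functions $f_j$ and $F_j^{\kappa,\kappa'}$ as $F_1,F_2,\ldots$. By a diagonal argument we can choose powers of two $R_\nu\leq L_\nu$, tending to infinity along $\omega$ so slowly that
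\[ \lim_\omega\|\E_{R_\nu}F_\alpha^\nu\|_2=\lim_{R\to\infty}\|\E_RF_\alpha\|\quad\text{for every }\alpha. \]
As in \eqref{eq:pyth}, it follows that
\begin{equation}\label{eq:slow}
\lim_{R\to\infty}\lim_\omega\|\E_RF_\alpha^\nu-\E_{R_\nu}F_\alpha^\nu\|_2=0\quad\text{for every }\alpha.
\end{equation}

Partition $\T_{L_\nu}$ into the cubes $Q$ of the grid $R_\nu\Z^d$. Let $f_j^Q$ be the function on $\T_{R_\nu}$ that agrees with $f_j^\nu$ on $Q$, and let $F_\alpha^Q$ be formed from $\mathbf{f}^Q$ in the same way as $F_\alpha^\nu$ is formed from $\mathbf{f}^\nu$. For $x\in Q$ and $\kappa\in\mathcal{D}$,
\[ |\kappa_M\ast(f_j^Q-f_j^\nu)(x)|\lesssim_\kappa\big(1+2^M\operatorname{dist}(x,\partial Q)\big)^{-1}. \]
Squaring, averaging over $Q$, and summing in $M\geq0$, we get
\begin{equation}\label{eq:boundary}
\fint_Q|F_\alpha^Q-F_\alpha^\nu|^2\lesssim_\alpha R_\nu^{-1}.
\end{equation}
Also, the average of $\cN_p(\mathbf{f}^Q)$ over all $Q$ equals $\cN_p(\mathbf{f}^\nu)+O(\max_j|p_j|/R_\nu)$.

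Attach to $Q$ the vector whose countably many coordinates are
\[ R_\nu^{-1},\qquad z_i:=\cN_{p^{(i)}}(\mathbf{f}^Q)-\Big(\prod_j\fint_Qf_j^\nu\Big)\int_G\chi,\qquad v_{\alpha,R}:=\|\E_RF_\alpha^Q-\E F_\alpha^Q\|_2^2. \]
All these vectors lie in one compact metrizable product space. Let $\pi_\nu$ be the distribution of the vector when $Q$ is chosen uniformly at random, and let $\pi$ be the weak limit of $\pi_\nu$ along $\omega$. By \eqref{eq:slow} and \eqref{eq:boundary},
\[ \int z_i\dd\pi=\cN_{p^{(i)}}(\mathbf{f})-\Pi(\mathbf{f})\int_G\chi,\qquad\lim_{R\to\infty}\int v_{\alpha,R}\dd\pi=0. \]
On the support of $\pi$ the coordinates $v_{\alpha,R}$ are non-increasing in $R$. Thus, at $\pi$-almost every point of the support, $v_{\alpha,R}\to0$ for all $\alpha$.

Such a point is the limit of vectors attached to some cubes $Q_1,Q_2,\ldots$ with sides tending to infinity. The sequence $(\mathbf{f}^{Q_t})_t$ is then a homogeneous tuple on a new sequence of tori. Applying \eqref{eq:indep} to it shows that $z_i\to0$ at that point. By dominated convergence $\int z_i\dd\pi\to0$, which is \eqref{eq:indep} for $\mathbf{f}$.

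\subsection{The structured part: proof of \eqref{eq:structured}}
By \eqref{eq:trivial} and Lemma~\ref{lm:equi}, replacing each $S_{-m}f_j$ with the sequence of constants $\E f_j$ changes $\cN_p$ by an amount that tends to $0$ as $m\to\infty$, uniformly in $p$. After this replacement the form equals $(\prod_j\M f_j)\int_G\chi$.

\subsection{The error part: proof of \eqref{eq:error}}
Fix $M=(M_\nu)$ and put $r_\nu:=2^{-M_\nu}\leq1$. Let $\cA_r$ consist of those $g\in\cA$ for which $g^\nu$ has spectrum in $\textup{B}(0,C/r_\nu)$, with some $C$ independent of $\nu$. For $y\in\R^d$ define the rescaled translation
\[ (T_yg)^\nu(x):=g^\nu(x+r_\nu y). \]
For $g\in\cA_r$ the map $y\mapsto T_yg$ is Lipschitz in the norm $\|\cdot\|_\infty$, by \eqref{eq:bernstein}.

The \emph{spectral measure} $\mu_g$ of $g\in\cA_r$ is the weak limit along $\omega$ of
\[ \mu_g^\nu:=\sum_\zeta|\widehat{g^\nu}(\zeta)|^2\,\delta_{r_\nu\zeta}. \]
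It is finite and compactly supported, and
\begin{equation}\label{eq:spectral}
\M\big(T_yg\,\overline{T_{y'}g}\big)=\int\ee\big(\xi\cdot(y-y')\big)\dd\mu_g(\xi).
\end{equation}
If $g=\kappa_M\ast f_j$ with $\kappa\in\cK^\circ$, then
\begin{equation}\label{eq:derived}
T_yg\,\overline{T_{y'}g}\ \text{ is equidistributed for all }y,y'\in\R^d.
\end{equation}
Indeed, translates of $\kappa$ lie in $\cK^\circ$, so they can be approximated in $\textup{L}^1$ by elements of $\mathcal{D}$. Hence the product is a uniform limit of $M_\nu$-th coordinates of functions $F_j^{\kappa',\kappa''}$, and these are equidistributed.

The first lemma shows that only the atoms of spectral measures matter. This is where we use the induction hypothesis.

\begin{lemma}\label{lm:mixing}
Let $g_0,\ldots,g_n\in\cA_r$, and suppose that $g_j=\kappa_M\ast f_j$ for some $j$ and some $\kappa\in\cK^\circ$. Then
\[ \limsup_p|\cN_p(g_0,\ldots,g_n)|\leq\Gamma\Big(\sum_\xi\mu_{g_j}(\{\xi\})^2\Big)^{1/4},\quad\text{where }\Gamma:=\prod_{l\neq j}\|g_l\|_\infty. \]
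\end{lemma}

\begin{proof}
Pass to a subsequence realizing the upper limit. Passing to a further subsequence and relabeling, we may assume that $j\neq0$ and that $p_0$ is a point of the configuration farthest from $p_j$. Translate so that $p_0=0$. Then $D:=|p_j|\to\infty$ and $|p_l|\leq2D$ for all $l$. We may thus also assume that $p_l/D\to w_l$, where $|w_j|=1$. As $d\geq2$, there is a skew-symmetric matrix $Z$ with $|Zw_j|=1$.

Fix $H>0$. Below, $o(1)$ denotes quantities tending to $0$ along the sequence of configurations, uniformly in $\nu$, $x$, $U$, and $h\in[0,H]$. In the integral defining $\cN_p(g_0^\nu,\ldots,g_n^\nu)$ substitute $U\mapsto U\exp(r_\nu hZ/D)$. This changes $\chi(U)$ by $o(1)$ and leaves the factor $g_0^\nu(x)$ untouched. Moreover,
\[ U\exp(r_\nu hZ/D)p_l=Up_l+r_\nu\big(hUZw_l+o(1)\big). \]
Averaging over $h$ and using the Lipschitz property, we get
\begin{align*}
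\cN_p(g_0^\nu,\ldots,g_n^\nu)=\int_G\int\chi(U)g_0^\nu(x)\fint_0^H\prod_{l=1}^n(T_{hUZw_l}g_l)^\nu(x+Up_l)\dd h\dd x\dd U+o(1).
\end{align*}
Put $\gamma_l^{U,h,h'}:=T_{hUZw_l}g_l\,\overline{T_{h'UZw_l}g_l}\in\cA$. The Cauchy--Schwarz inequality bounds $|\cN_p(g_0,\ldots,g_n)|^2$ by
\[ \|g_0\|_\infty^2\lim_\omega\fint_0^H\!\fint_0^H\!\int_G\int\prod_{l=1}^n\big(\gamma_l^{U,h,h'}\big)^\nu(x+Up_l)\dd x\dd U\dd h\dd h'+o(1). \]

The elements $\gamma_l^{U,h,h'}$ do not depend on $p$, and they depend continuously on $(U,h,h')$ in the norm $\|\cdot\|_\infty$. Using a fine continuous partition of unity in $U$ and a fine partition of $[0,H]^2$, we can therefore approximate the last integral, uniformly in $p$ and $\nu$, by a finite linear combination of weighted counting forms for the $n$ points $p_1,\ldots,p_n$. The induction hypothesis applies to each of them. Hence
\begin{align*}
\limsup_p|\cN_p(g_0,\ldots,g_n)|^2
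&\leq\|g_0\|_\infty^2\fint_0^H\!\fint_0^H\!\int_G\big|\Pi\big(\gamma_1^{U,h,h'},\ldots,\gamma_n^{U,h,h'}\big)\big|\dd U\dd h\dd h'\\
&\leq\Gamma^2\Big(\fint_0^H\!\fint_0^H\!\int_G\big|\M\gamma_j^{U,h,h'}\big|^2\dd U\dd h\dd h'\Big)^{1/2},
\end{align*}
where we used \eqref{eq:derived} and \eqref{eq:Pibound}. The vector $u=UZw_j$ is uniformly distributed on the unit sphere. By \eqref{eq:spectral}, the expression in the last parentheses equals
\[ \iiint\Big|\fint_0^H\ee\big(h(\xi-\xi')\cdot u\big)\dd h\Big|^2\dd\sigma_1(u)\dd\mu_{g_j}(\xi)\dd\mu_{g_j}(\xi'). \]
As $H\to\infty$, this tends to $(\mu_{g_j}\otimes\mu_{g_j})(\{\xi=\xi'\})=\sum_\xi\mu_{g_j}(\{\xi\})^2$.
\end{proof}

Call $g\in\cA_r$ \emph{pure with frequency} $\xi\in\R^d$ if $g^\nu$ has spectrum in $\textup{B}(\xi/r_\nu,\rho_\nu/r_\nu)$ for some numbers $\rho_\nu>0$ with $\lim_\omega\rho_\nu=0$. In that case \eqref{eq:bernstein} gives
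\begin{equation}\label{eq:pure}
g^\nu(x+r_\nu y)=\ee(\xi\cdot y)g^\nu(x)+O(\rho_\nu|y|\,\|g\|_\infty).
\end{equation}
The second lemma is where non-resonance enters.

\begin{lemma}\label{lm:pure}
If $g_0,\ldots,g_n$ are pure with frequencies $\xi_0,\ldots,\xi_n$, not all zero, then $\lim_p\cN_p(g_0,\ldots,g_n)=0$.
\end{lemma}

\begin{proof}
If $\sum_j\xi_j\neq0$, then the integral in $x$ vanishes for most $\nu$. So assume $\sum_j\xi_j=0$, and put
\[ \Phi_p(U):=\sum_{j=0}^n\xi_j\cdot Up_j,\qquad D:=\|\Phi_p\|_{\textup{L}^2(G)}. \]
For $d\geq3$ the matrix entries of $U$ are orthogonal in $\textup{L}^2(G)$, by Schur's relations. For $d=2$ we have $\xi\cdot Up=\operatorname{Re}(\overline\xi e^{\mathrm{i}\theta}p)$. Writing $\xi_{j,a}$ for the coordinates of $\xi_j$, we obtain
\[ D^2=\frac1d\sum_{a=1}^d\Big|\sum_j\xi_{j,a}p_j\Big|^2\quad(d\geq3),\qquad D^2=\frac12\Big|\sum_j\overline{\xi_j}p_j\Big|^2\quad(d=2). \]
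In both cases $D\geq|p(c)|/\sqrt d$ for a fixed relation $c$, so $D\to\infty$.

The functions $\Phi_p/D$ lie in the finite-dimensional space spanned by the matrix entries of $U$. It is enough to prove the claim along subsequences on which they converge, together with their derivatives, to some $\Phi$. The limit has mean $0$ and norm $1$, so it is not constant. Hence there is a skew-symmetric $Z$ such that
\[ \Phi'(U):=\frac{\textup{d}}{\textup{d}s}\Big|_{s=0}\Phi\big(U\exp(sZ)\big) \]
is not identically zero. Since $\Phi'$ is real-analytic and $G$ is connected, $\Phi'\neq0$ almost everywhere.

Fix $H>0$ and substitute $U\mapsto U':=U\exp(r_\nu hZ/D)$ for $h\in[0,H]$. The vectors $(U'-U)p_j/r_\nu$ may be large, but for a fixed $p$ they are bounded uniformly in $\nu$, $U$, and $h$. So \eqref{eq:pure} shows that, up to a uniform error vanishing along $\omega$, the substitution multiplies $\prod_jg_j^\nu(x+Up_j)$ by
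\[ \ee\Big(\frac{\Phi_p(U')-\Phi_p(U)}{r_\nu}\Big)=\ee\big(h\Phi'(U)+o(1)\big). \]
Here $o(1)$ is as in the previous proof, and we used Taylor's formula for $\Phi_p/D$. Also $\chi(U')=\chi(U)+o(1)$. Averaging over $h$ gives
\[ \limsup_p|\cN_p(g_0,\ldots,g_n)|\leq\Big(\prod_j\|g_j\|_\infty\Big)\int_G\Big|\fint_0^H\ee\big(h\Phi'(U)\big)\dd h\Big|\dd U. \]
The right-hand side tends to $0$ as $H\to\infty$.
\end{proof}

We now prove a claim slightly more general than \eqref{eq:error}: the limit $\lim_p\cN_p(g_0,\ldots,g_n)$ vanishes whenever each $g_j$ is either pure or of the form $\kappa^j_M\ast f_j$ with $\kappa^j\in\cK$, provided that $0\notin\operatorname{supp}\mu_{g_l}$ for at least one $l$. We use induction on the number of entries that are not pure. If there are none, then either $g_l$ has a nonzero frequency and Lemma~\ref{lm:pure} applies, or $\|g_l\|=0$ and \eqref{eq:trivial} applies.

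Otherwise take an entry $g=g_j=\kappa_M\ast f_j$ that is not pure, and let $\mu:=\mu_g$. Given $\varepsilon>0$, choose a finite set $\Xi\subset\R^d$ containing $0$ such that $\sum_{\xi\notin\Xi}\mu(\{\xi\})^2<\varepsilon^4$. Let $P_{\xi,\rho}$ be the Fourier multiplier with symbol $\zeta\mapsto\widehat\varphi((r_\nu\zeta-\xi)/\rho)$. Its norm on $\textup{L}^\infty$ is at most $\|\varphi\|_1$. Choose $\rho_\nu$ tending to $0$ along $\omega$ so slowly that
\[ \lim_\omega\mu_g^\nu\big(\textup{B}(\xi,\rho_\nu)\big)=\mu(\{\xi\})\quad\text{for all }\xi\in\Xi. \]
Then $g_{[\xi]}:=(P_{\xi,\rho_\nu}g^\nu)_\nu$ is pure with frequency $\xi$, its spectral measure is at most $\mu$, and
\[ \|P_{\xi,\rho}g-g_{[\xi]}\|^2\leq\mu\big(\overline{\textup{B}}(\xi,2\rho)\big)-\mu(\{\xi\})\longrightarrow0\quad\text{as }\rho\to0. \]
Fix $\rho$ so small that the balls $\textup{B}(\xi,2\rho)$, $\xi\in\Xi$, are disjoint and that $\sum_{\xi\in\Xi}\|P_{\xi,\rho}g-g_{[\xi]}\|<\varepsilon$. Decompose
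\[ g=\sum_{\xi\in\Xi}g_{[\xi]}+\sum_{\xi\in\Xi}\big(P_{\xi,\rho}g-g_{[\xi]}\big)+g^\flat,\qquad g^\flat:=g-\sum_{\xi\in\Xi}P_{\xi,\rho}g. \]
The contribution of the first sum tends to $0$ by the present induction. The second sum contributes at most $\Gamma\varepsilon$ by \eqref{eq:trivial}, with $\Gamma$ as in Lemma~\ref{lm:mixing}. Finally, $g^\flat=\widetilde\kappa_M\ast f_j$ for some $\widetilde\kappa\in\cK^\circ$, because $0\in\Xi$. The spectral measure of $g^\flat$ is at most $\mu$ and vanishes on $\Xi$. By Lemma~\ref{lm:mixing}, $g^\flat$ contributes at most $\Gamma\varepsilon$ in the limit. Since $\Gamma$ does not depend on $\varepsilon$, the claim follows, and so does \eqref{eq:error}.

\subsection{The uniform part: proof of \eqref{eq:uniform}}
Fix a model \eqref{eq:model}. We first work with a fixed $\nu$, which we suppress. Let $\mathcal{T}$ be any finite set of positive integers disjoint from $\cS_\nu$. Our bounds will be uniform in $\mathcal{T}$, which suffices because the series in \eqref{eq:uniform} converges absolutely by \eqref{eq:LP}. Write
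\[ a_M:=\Delta_Mf_j,\qquad b_M:=\Delta_{M-s_k}f_k,\qquad\ell:=|p_k-p_j|. \]
Regard $(x,U)$ as a random point of $\T_L\times G$, denote the expectation by $\mathbf{E}$, and put $y_l:=x+Up_l$. Each $y_l$ is uniformly distributed and independent of $U$. Define
\begin{gather*}
v_M:=a_M(y_j)b_M(y_k)\mathbf{1}_{\mathcal{T}}(M),\qquad w_M:=\prod_{l\neq j,k}S_{M-s_l}f_l(y_l),\\
V:=\sum_M|v_M|,\qquad V^*:=\sup_{M'}\Big|\sum_{M\leq M'}v_M\Big|.
\end{gather*}
Then $|\sum_{M\in\mathcal{T}}\cL_{p,M}|\leq\mathbf{E}|\sum_Mw_Mv_M|$. We have $|w_M|\lesssim1$, and $\mathbf{E}V^2\lesssim1$ by \eqref{eq:LP}.

\smallskip
\emph{Step 1: removing the factors $w_M$.} Take $0<\tau<1$ and let $J:=\sum_{l\neq j,k}J_\tau f_l(y_l)$. For each $(x,U)$ split the positive integers into consecutive intervals, starting a new interval whenever some factor of $w_M$ differs by more than $\tau$ from its value at the start of the current one. There are at most $J+1$ intervals. On each of them $w_M$ is constant up to $O(\tau)$, and the sum of $v_M$ has modulus at most $2V^*$. Thus
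\[ \Big|\sum_Mw_Mv_M\Big|\lesssim\tau V+(J+1)V^*. \]
By \eqref{eq:jump}, the event $\{J>\tau^{-4}\}$ has probability $O(\tau^2)$. On that event we use the trivial bound $O(V)$ and the Cauchy--Schwarz inequality. Altogether,
\begin{equation}\label{eq:step1}
\Big|\sum_{M\in\mathcal{T}}\cL_{p,M}\Big|\lesssim\tau+\tau^{-4}\,\mathbf{E}V^*.
\end{equation}

\smallskip
\emph{Step 2: a martingale in the angle.} Let $m\geq1$ be an integer and suppose that $\ell\geq2^m$. We claim that
\begin{equation}\label{eq:step2}
\mathbf{E}V^*\lesssim2^{-m/4}+m\Theta,\quad\text{where }\Theta^2:=\sum_{M\in\mathcal{T}}\mathbf{E}\,|a_M(y_j)|^2|b_M(y_k)|^2.
\end{equation}
The pair $(y_j,y_k)$ has the same distribution as $(y,y+\ell W\gamma(\theta))$, where $y\in\T_L$, $W\in G$, $\theta\in[0,1)$ are independent and uniformly distributed, and
\[ \gamma(\theta):=(\cos2\pi\theta,\sin2\pi\theta,0,\ldots,0). \]
Put $B_M:=b_M(y+\ell W\gamma(\theta))$ and $t_M:=M+\lfloor\log_2\ell\rfloor$. Let $\mathcal{E}_t$ denote averaging in $\theta$ over dyadic intervals of length $2^{-t}$, with $y$ and $W$ held fixed. Decompose
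\[ B_M=(1-\mathcal{E}_{t_M+m})B_M+\mathcal{E}_{t_M-m}B_M+(\mathcal{E}_{t_M+m}-\mathcal{E}_{t_M-m})B_M. \]

For the first piece, Poincar\'e's inequality in $\theta$ gives
\[ \mathbf{E}\big|(1-\mathcal{E}_{t_M+m})B_M\big|^2\lesssim\big(2^{-t_M-m}\ell\big)^2\|\nabla b_M\|_2^2\lesssim2^{-2m}\|b_M\|_2^2. \]
For the second piece, let $I$ be a dyadic interval of length $2^{m-t_M}\leq1/2$. Apply Plancherel's theorem in $y$ and then integrate in $W$. This yields
\[ \int_G\int\Big|\fint_IB_M\dd\theta\Big|^2\dd y\dd W=\sum_\zeta|\widehat{b_M}(\zeta)|^2\fint_I\fint_I\widehat{\sigma_1}\big(\ell|\gamma(\theta)-\gamma(\theta')|\zeta\big)\dd\theta\dd\theta'. \]
Here $|\gamma(\theta)-\gamma(\theta')|\gtrsim|\theta-\theta'|$, and $|\zeta|\gtrsim2^M$ on the spectrum of $b_M$. So \eqref{eq:decay} implies
\[ \mathbf{E}\big|\mathcal{E}_{t_M-m}B_M\big|^2\lesssim(\ell2^M|I|)^{-1/2}\|b_M\|_2^2\lesssim2^{-m/2}\|b_M\|_2^2. \]
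Consequently, the first two pieces contribute at most a constant multiple of $2^{-m/4}\sum_M\|a_M\|_2\|b_M\|_2\lesssim2^{-m/4}$ to $\mathbf{E}V^*$.

For the third piece, restrict $M\in\mathcal{T}$ to one residue class modulo $2m$. For fixed $y$ and $W$ the functions
\[ a_M(y)\,(\mathcal{E}_{t_M+m}-\mathcal{E}_{t_M-m})B_M \]
are then martingale differences in $\theta$. Each is an orthogonal projection of $a_M(y)B_M$, since $a_M(y)$ does not depend on $\theta$. By Doob's inequality, the supremum of their partial sums has $\textup{L}^2$ norm at most $2\Theta$. Summing over the $2m$ classes proves \eqref{eq:step2}.

\smallskip
\emph{Step 3: the size of $\Theta$.} Let $F:=F_j^{\psi,\psi}=(|a_M|^2)_{M\geq0}$. We have
\[ \Theta^2=\sum_{M\in\mathcal{T}}\int\big(|a_M|^2\ast\sigma_\ell\big)\,|b_M|^2, \]
and $\sum_M\|b_M\|_4^4\lesssim\sum_M\|b_M\|_2^2\lesssim1$. The Cauchy--Schwarz and triangle inequalities give
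\[ \Theta^2\lesssim\|F\ast\sigma_\ell-\E F\|_2+\Big(\sum_{M\in\mathcal{T}}\|a_M\|_2^4\Big)^{1/2}\lesssim\|F\ast\sigma_\ell-\E F\|_2+\eta^{1/2}, \]
because $\|a_M\|_2^2\leq\eta$ for $M\in\mathcal{T}$.

Now restore the index $\nu$. Since $F$ is equidistributed and $\ell\to\infty$, Lemma~\ref{lm:equi} shows that $\lim_p\|F\ast\sigma_\ell-\E F\|=0$. Combining this with \eqref{eq:step1} and \eqref{eq:step2}, we get
\[ \limsup_p\,\lim_\omega\Big|\sum_{M\geq1,\,M\notin\cS_\nu}\cL^\nu_{p,M}\Big|\lesssim\tau+\tau^{-4}\big(2^{-m/4}+m\eta^{1/4}\big). \]
Let $\eta\to0$, then $m\to\infty$, and finally $\tau\to0$. This proves \eqref{eq:uniform} and completes the proof of Theorem~\ref{thm:indep}.

\section{Linear relations: proofs of the main results}\label{sec:relations}

\subsection{Finitely many relations: proof of Theorem~\ref{thm:main}}
There are uncountably many relations, so the passage from sequences to a finite list needs an argument.

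\begin{lemma}\label{lm:select}
Suppose that a set $\mathcal{B}$ of configurations is not covered by finitely many sets of the form $\{p:|p(c)|<1\}$, where $c$ is a relation. Then $\mathcal{B}$ contains a non-resonant sequence.
\end{lemma}

\begin{proof}
The sets $\{p\in\mathcal{B}:|p(c)|\geq1\}$ have the finite intersection property, so they all belong to some ultrafilter $\mathcal{U}$ on $\mathcal{B}$. Positive multiples of a relation are relations, so $\lim_{\mathcal{U}}|p(c)|=\infty$ for every relation $c$.

Let $\mathcal{C}_0:=\{c\in\K^{n+1}:\sum_jc_j=0\}$. Given a nonzero subspace $\mathcal{C}_k\subseteq\mathcal{C}_0$, let $D_k(p)$ be the norm of the linear map $c\mapsto p(c)$ on $\mathcal{C}_k$. Then
\begin{equation}\label{eq:flag}
D_k(p)\to\infty\quad\text{and}\quad p|_{\mathcal{C}_k}/D_k(p)\to\Lambda_k
\end{equation}
along $\mathcal{U}$, for some linear map $\Lambda_k\colon\mathcal{C}_k\to\R^d$ of norm $1$. Put $\mathcal{C}_{k+1}:=\ker\Lambda_k$. The dimension drops at every step, so the process ends with the zero subspace.

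There are only finitely many conditions \eqref{eq:flag}, so they also hold along some sequence in $\mathcal{B}$. Every relation $c$ lies in some $\mathcal{C}_k\setminus\mathcal{C}_{k+1}$. Along our sequence we then have $|p(c)|/D_k(p)\to|\Lambda_kc|>0$, and hence $|p(c)|\to\infty$.
\end{proof}

We may assume that $A$ is Borel. Write $\delta:=\dens(A)$. Tiling large cubes by smaller ones shows that for each $\nu$ there is $x_\nu\in\R^d$ such that $A$ has density at least $\delta-1/\nu$ in $x_\nu+[0,2^\nu)^d$. Let $f^\nu$ be the function on $\T_{2^\nu}$ that agrees with $\mathbf{1}_{A-x_\nu}$ on $[0,2^\nu)^d$, and take $\chi=1$. Periodization changes the normalized count of copies of $p$ by $O(2^{-\nu}\max_j|p_j|)$. Therefore
\[ \dens_p(A)\geq\cN_p(f,\ldots,f)\quad\text{for every }p. \]
Jensen's inequality gives $\Pi(f,\ldots,f)\geq(\M f)^{n+1}\geq\delta^{n+1}$. By Theorem~\ref{thm:indep}, the set
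\[ \mathcal{B}:=\{p:\dens_p(A)<\delta^{n+1}-\varepsilon\} \]
contains no non-resonant sequence. By Lemma~\ref{lm:select} it is covered by finitely many sets $\{p:|p(c^t)|<1\}$. This proves Theorem~\ref{thm:main}.

\subsection{Anisotropic families: proofs of Theorem~\ref{thm:aniso} and Corollary~\ref{cor:uniform}}
Let $c^1,\ldots,c^N$ be given by Theorem~\ref{thm:main} with $\varepsilon=\dens(A)^{n+1}/2$, and let $c$ be any one of them. In each case we only need to check that $|p(c)|\geq1$. Note that $(c_1,\ldots,c_n)\neq0$.

In Theorem~\ref{thm:aniso} we have $p(c)=\sum_{k\geq1}c_kq_k(\lambda)$. This is a nonzero finite sum of positive powers of $\lambda$ with vector coefficients, so its norm tends to infinity.

In part (a) of the corollary, put $p_0=0$ and let $k\geq1$ be the last index with $c_k\neq0$. For $\lambda_0\geq1$,
\[ |p(c)|\geq|p_k|\Big(|c_k|-\lambda_0^{-1}\sum_{l<k}|c_l|\Big), \]
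which is at least $1$ when $\lambda_0$ is large. In part (b) the coefficients are real. If $c_j\neq0$, then $p(c)/c_j$ is the difference between $p_j$ and an affine combination of the other vertices, so $|p(c)|\geq|c_j|\lambda_0$. In part (c), the exceptional subspaces are $\{p:p(c^t)=0\}$. Outside them $|(\lambda p)(c^t)|\to\infty$ as $\lambda\to\infty$. For $p=(0,1,z)$, each equation $c_1+c_2z=0$ has at most one solution.

\subsection{Necessity: proof of Theorem~\ref{thm:converse}}
If the sequence is non-resonant, then the stated property follows from Theorem~\ref{thm:main} and the inequality $|q(c)|\geq|p^{(i)}(c)|-C\sum_j|c_j|$.

Conversely, suppose that $|p^{(i)}(c)|$ stays bounded along a subsequence for some relation $c$. Moving one point with a nonzero coefficient by a bounded amount, we obtain configurations $q^{(i)}$ with $|q^{(i)}(c)|=1/2$. Consider
\[ A:=\Big\{x\in\R^d:\operatorname{dist}(c_jx,\Z^d),\ \operatorname{dist}(\overline{c_j}x,\Z^d)<\frac1{2(n+1)}\text{ for all }j\Big\}. \]
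This set has positive upper Banach density. To see this, partition $(\R^d/\Z^d)^{2n+2}$ into finitely many small boxes. The preimage of one of them under $x\mapsto(c_jx,\overline{c_j}x)_j$ has positive upper Banach density, and its translate by minus any of its points lies in $A$.

If $(y_0,\ldots,y_n)$ is an isometric copy of $q^{(i)}$, then at least one of the vectors $\sum_jc_jy_j$ and $\sum_j\overline{c_j}y_j$ has norm $1/2$. The second one is needed only for reflections of the plane. A vector of norm $1/2$ is at distance $1/2$ from $\Z^d$. If all $y_j$ belonged to $A$, both vectors would be at a smaller distance from $\Z^d$. So $A$ contains no isometric copy of any $q^{(i)}$.

\section{Closing remarks}\label{sec:closing}

\subsection{Configurations satisfying exact relations}
Theorem~\ref{thm:main} makes no claim about configurations lying on the exceptional subspaces. In particular, it does not recover the theorems on boxes from \cite{LM2,K}, since vertices of a parallelogram always satisfy a relation. Nor does it decide a prescribed planar triangle under isotropic dilations, as that shape could be one of the finitely many exceptions for a given set. For such families Lemma~\ref{lm:pure} is false, and Graham's theorem shows that sphericity has to play a role.

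\subsection{Quantitative aspects}
The constant $\dens(A)^{n+1}$ in Theorem~\ref{thm:main} cannot be increased. For a $\Z^d$-periodic set $A$, Theorem~\ref{thm:indep} gives $\dens_p(A)\to\dens(A)^{n+1}$ along every non-resonant sequence. On the other hand, our proof gives no bound on the number $N$ of relations. It would be interesting to know whether $N$ can be bounded in terms of $d$, $n$, and $\varepsilon$ alone.

\end{document}
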